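\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{defi}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title[Global Uniqueness of Large CMC Hypersurfaces]{Global Uniqueness of Large Hypersurfaces with Constant Mean Curvature for Isolated Systems with General Asymptotics}
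\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete asymptotically flat manifold of dimension $n\ge3$ with non-negative scalar curvature and any decay rate $q>(n-2)/2$. We prove that large embedded hypersurfaces with constant mean curvature can pass through a fixed compact set only if the regions they bound converge to Euclidean half-spaces contained in $M$. Under a decay condition on the gradient of the scalar curvature, this needs no stability and no area bound. We deduce that a large stable hypersurface with constant mean curvature is a leaf of the canonical foliation as soon as it encloses a given point of non-zero curvature, or a component of the horizon. The points for which this uniqueness fails are exactly those lying in a Euclidean half-space. In dimension three, there are no such points if the mass is positive and the Regge--Teitelboim condition holds.
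\end{abstract}
\maketitle

\section{Introduction}

The end of an asymptotically flat manifold with positive mass is foliated by stable spheres with constant mean curvature (CMC). This foliation describes the center of mass of an isolated system, so one wants to know whether its leaves are the only large CMC hypersurfaces around the system. A competitor might stay far out and be off center. It might also pass through the compact part of the manifold, where the asymptotics give no information. The second possibility is the main subject of this paper.

The foliation was constructed by Huisken and Yau \cite{HY} and by Ye \cite{Ye} for metrics asymptotic to Schwarzschild. Metzger \cite{Met}, Huang \cite{Huang} and Nerz \cite{Nerz} weakened the asymptotics in dimension three, and Eichmair and Koerber \cite{EK} treated general asymptotics in all dimensions. Huang also proved uniqueness among stable spheres outside a ball whose radius grows like a power of $1/H$. For stable spheres enclosing a fixed large ball, uniqueness is due to Qing and Tian \cite{QT} for Schwarzschild asymptotics, to Ma \cite{Ma} for the decay rate $1$, and to Eichmair and Koerber \cite{EK} for all rates when the scalar curvature is non-negative. These results are three-dimensional. See \cite{CM} for a recent survey.

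Less is known about hypersurfaces which enter the compact part. In dimension three, Eichmair and Metzger \cite{EM} excluded large stable ones when the scalar curvature is positive. Carlotto, Chodosh and Eichmair \cite[Theorem 1.10]{CCE} allowed non-negative scalar curvature, provided that there is no totally geodesic flat plane along which it vanishes. This is one step in the classification of Chodosh and Eichmair \cite{CE} for scalar-flat metrics asymptotic to Schwarzschild. Both arguments combine stability with the Gauss--Bonnet theorem. For isoperimetric regions see \cite{CESY,EK2}, and for the exact Schwarzschild metric, where no stability is needed, see Brendle \cite{Br}. With general asymptotics there is a real obstruction. Carlotto and Schoen \cite{CS} constructed scalar-flat metrics of positive mass which are Euclidean on a half-space, and round spheres of any size in that half-space come near the compact part.

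In this paper, we show that a Euclidean half-space is the only obstruction. This holds in every dimension, without a spin assumption, and also for unstable hypersurfaces. We begin with the definitions. We write $f=O_j(|x|^{-a})$ if $\partial^if=O(|x|^{-a-i})$ for $0\le i\le j$.

\begin{defi}\label{AF}
A connected complete Riemannian manifold $(M,g)$ of dimension $n\ge3$, whose boundary is empty or minimal, is asymptotically flat (AF) if the complement of a compact set has coordinates $\{|x|>R_0\}\subset\R^n$ in which
\[
h_{ij}:=g_{ij}-\delta_{ij}=O_3(|x|^{-q})\quad\text{for some } q>\frac{n-2}{2},
\]
and the scalar curvature $R_g$ is integrable and is $o(|x|^{-n})$.
\end{defi}

We extend $|x|$ to a smooth positive function on $M$ and set $B_\tau=\{|x|<\tau\}$. The ADM mass is
\[
m=\frac{1}{2(n-1)|S^{n-1}|}\lim_{\tau\to\infty}\int_{|x|=\tau}\sum_{i,j}(h_{ij,i}-h_{ii,j})\frac{x^j}{|x|}\,d\sigma_e .
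\]
If $m>0$, the complement of a compact set is foliated by stable spheres $\Sigma_H$ with constant mean curvature $H\in(0,H_0)$, which exhaust $M$ as $H\to0$ \cite{EK}. We call them the \emph{leaves}. For unstable hypersurfaces we use one more condition:
\begin{equation}\label{GRADR}
\int_M|x|\,|\nabla R_g|<\infty .
\end{equation}
By the constraint equations, it holds for all vacuum initial data sets whose second fundamental form is $O_1(|x|^{-1-q})$.

\begin{defi}
A CMC hypersurface is a closed connected embedded hypersurface $N\subset M\setminus\partial M$ which, together with some components of $\partial M$, bounds a compact domain $\Omega$, and which has constant mean curvature $H$ with respect to the outward normal $\nu$. A flat half-space is the image of a proper isometric embedding of $\{y\in\R^n:y^n\ge0\}$ into $M$.
\end{defi}

As usual, $N$ is \emph{stable} if $\int_N(|A|^2+Ric(\nu,\nu))f^2\le\int_N|\nabla f|^2$ whenever $\int_Nf=0$. It is \emph{outward minimizing} if enlarging $\Omega$ never decreases the area of its boundary in the interior of $M$. We can now state the results.

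\begin{THM}\label{THM1}
Let $(M,g)$ be AF with $R_g\ge0$ and $m>0$. For a compact set $K\subset M$, the following are equivalent:
\begin{enumerate}
\item $K$ meets no flat half-space;
\item there is $V$ so that every stable CMC hypersurface with $\Omega\cap K\ne\emptyset$ and $|\Omega|\ge V$ is a leaf.
\end{enumerate}
\end{THM}

For example, $K$ can be a single point at which the curvature tensor is not zero. It can also be $\partial M$, which meets no flat half-space by the maximum principle. Thus the leaves are the only large stable CMC hypersurfaces which enclose a component of the horizon.

Ma \cite{Ma2} showed that stability cannot simply be omitted from the theorem of Qing and Tian. Nevertheless, unstable hypersurfaces must also enclose the centered ball of the expected radius.

\begin{THM}\label{THM2}
Let $(M,g)$ be AF with $R_g\ge0$, $m>0$ and \eqref{GRADR}. Let $K$ be a compact set which meets no flat half-space. Given $\epsilon\in(0,1)$, there is $V$ so that every CMC hypersurface with $\Omega\cap K\neq\emptyset$, $|\Omega|\ge V$ and $H\le1/V$ satisfies $H>0$ and
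\[
B_{(1-\epsilon)(n-1)/H}\subset\Omega .
\]
If $N$ is also outward minimizing, then it is a leaf.
\end{THM}

Both theorems rest on the following rigidity statement, which is our main result.

\begin{THM}\label{THM3}
Let $(M,g)$ be AF with $R_g\ge0$. Let $N_k$ be CMC hypersurfaces which meet a fixed compact set, with $|\Omega_k|\to\infty$. Assume either that \eqref{GRADR} holds and $H_k\to0$, or that each $N_k$ is stable. Then a subsequence of $\Omega_k$ converges, locally in the Hausdorff distance, to a flat half-space or to the union of two flat half-spaces with disjoint interiors.
\end{THM}

The parity condition under which Huang \cite{Huang} identified the center of the foliation removes the obstruction.

\begin{COR}\label{RT}
Let $(M,g)$ be AF with $n=3$ and $m>0$, and assume the Regge--Teitelboim condition $g_{ij}(x)-g_{ij}(-x)=O_2(|x|^{-1-q})$. Then $M$ contains no flat half-space. Hence every compact set is admissible in Theorems \ref{THM1} and \ref{THM2}.
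\end{COR}

\begin{rmk}
We do not classify the outlying hypersurfaces, for which $\Omega$ leaves every compact set. We use the positive mass theorem in this form: on a complete manifold without boundary, with non-negative scalar curvature and finitely many asymptotically flat ends, each end has non-negative mass. See \cite{SY,Sch} for $n\le7$ and \cite{SY2} for all $n$.
\end{rmk}

The idea behind Theorem \ref{THM3} is that the mass inside $\Omega$ exerts a force on $N$ which nothing at the scale $1/H$ can balance. So the local limit of $\Omega_k$ has no positive mass, and the positive mass theorem makes it flat. We have no curvature estimates, and the limit of $N_k$ might be singular or have several sheets joined by necks. We therefore work with the torsion function of $\Omega$. In Euclidean space, this function appears in Reilly's proof of Alexandrov's theorem \cite{Re} and in the stability results \cite{CiM,MP}, and the function $P$ below goes back to Weinberger \cite{We}. Our use of the positive mass theorem borrows the deformation arguments of Schoen and Yau \cite{SY} and Lohkamp \cite{Lo}, and the doubling of \cite{ABL,Miao}.

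Section 2 contains the estimates on the torsion function. In Section 3 we remove the necks and prove Theorem \ref{THM3}. In Section 4 we locate the hypersurfaces which enclose a large ball, and prove Theorems \ref{THM1} and \ref{THM2} and Corollary \ref{RT}.

\section{Estimates on the Torsion Function}

Set $\gamma=(n-2)/2$. After decreasing $q$, we have $\gamma<q<2\gamma$. We consider a sequence $N=N_k$ of CMC hypersurfaces such that $\Omega$ meets a fixed compact set and $|\Omega|\to\infty$. We omit the index and pass to subsequences freely. The symbol $o(1)$ refers to $k\to\infty$, the constants $c,C>0$ do not depend on $k$, and $\|\cdot\|$ is the $L^2$ norm on the domain under consideration.

Let $\overline r=\max_N|x|$, which tends to infinity. Comparison with a coordinate sphere gives
\[
H=\frac{n-1}{\lambda},\qquad 0<\lambda\le2\overline r .
\]
There are two cases, \emph{crossing} and \emph{enclosing}:
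\begin{enumerate}
\item[(C)] $N$ meets $B_\rho$ for a fixed $\rho$;
\item[(E)] $\rho:=\min_N|x|\to\infty$ and $B_\rho\subset\Omega$. Here comparison gives $\rho\le(1+o(1))\lambda$.
\end{enumerate}

Let $X=\frac12\nabla|x|^2$, so that $\nabla X=I+O_1(|x|^{-q})$. Fix a smooth non-decreasing function $\zeta_0$ which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Let $\zeta=\zeta_0(|x|/t)$, where $t\ge t_0$ and $t_0$ is a large constant. Since $\nabla\zeta$ is a non-negative multiple of $X$,
\begin{equation}\label{SIGN}
\tr_N(X\otimes d\zeta)\ge0 .
\end{equation}

\begin{lemma}\label{STABLE}
If each $N$ is stable, then $\overline r\le C\lambda$. In particular, $\lambda\to\infty$.
\end{lemma}
\begin{proof}
Take $t=t_0$. The first variation formula and \eqref{SIGN} give
\[
|N\setminus B_{2t}|\le\int_N\dv_N(\zeta X)=H\int_\Omega\dv(\zeta X)\le C\overline r^{\,n}/\lambda .
\]
Suppose that $\overline r/\lambda\to\infty$. Then $N$ has points with $|x|=\overline r/2$ and $|x|=\overline r$. The geodesic balls of radius $\overline r/8$ about them are disjoint. On one of these, with center $z$, the stability inequality holds for all compactly supported functions. There $|A|^2+Ric(\nu,\nu)\ge\lambda^{-2}$, so a linear cut-off function gives $|N\cap B(z,\tau+2\lambda)|\ge4|N\cap B(z,\tau)|$. By monotonicity, $|N\cap B(z,\lambda)|\ge c\lambda^{n-1}$. Hence $4^{c\overline r/\lambda}\le C(\overline r/\lambda)^n$, a contradiction.
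\end{proof}

From now on, we assume that $R_g\ge0$ on $M$, that $\lambda\to\infty$, and that
\begin{equation}\label{ALT}
\text{either \eqref{GRADR} holds or }\overline r\le C\lambda .
\end{equation}

In case (C), we take $t=t_0$ unless stated otherwise. We also allow $t$ to depend on $k$, as long as $t\geq t_0$ and $t^n=o(\lambda)$.

In case (E), we set $\zeta\equiv1$ and $t=\rho$, and we replace $M$ by $\R^n$ with the metric $\delta+\zeta_0(4|x|/\rho)h$. This changes nothing outside $B_{\rho/2}$. The scalar curvature $R$ of the new metric satisfies
\begin{equation}\label{MOMENTS}
\int_{B_{\rho/2}}R=\mm+o(1),\qquad\int_{B_{\rho/2}}x^iR=o(\rho),\qquad\int_{B_{\rho/2}}|R|\le C\rho^{2\gamma-q},
\end{equation}
where $\mm=2(n-1)|S^{n-1}|m$. To see this, fix a smooth extension of $h$ to $\R^n$. The linearized scalar curvature $\mathcal Lh=\sum(h_{ij,ij}-h_{ii,jj})=R_g+O(|x|^{-2-2q})$ is integrable, with integral $\mm$. Its integrals against affine functions over $B_{\rho/2}$ depend only on $h$ and $\partial h$ on the boundary. The non-linear terms contribute $O(\rho^{2\gamma-2q})$ to the first integral, and $\rho$ times as much to the second.

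In both cases, put
\[
r=\sqrt{\rho^2+|x|^2},\qquad s=\frac{\lambda r}{\lambda+r},\qquad\eta=1-\zeta_0(|x|/\lambda).
\]
Then $s$ is comparable to $\min\{r,\lambda\}$, and
\[
|Rm|+r|\nabla Rm|\le Cr^{-2-q},\qquad\int_{\spt\zeta}r^{-2-2q}\le Ct^{2\gamma-2q}.
\]

The \emph{torsion function} $u$ is defined by
\[
\Delta u=-n/\lambda\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\]
Let $d=\dist(\cdot,\partial\Omega)$ on $\Omega$. We extend $u$ and $d$ by zero. Define
\[
S=\nabla^2u+\frac g\lambda,\qquad P=|\nabla u|^2+\frac{2u}\lambda,\qquad v=\sqrt P-1 .
\]
For a Euclidean ball of radius $\lambda$, both $S$ and $v$ vanish. In general, $P>0$ by the Hopf lemma, $S$ is trace-free, and
\begin{equation}\label{P}
\nabla P=2S\nabla u,\qquad|\nabla v|\le|S|,\qquad\Delta P=2|S|^2+2Ric(\nabla u,\nabla u).
\end{equation}
On $\partial\Omega$ we write $w=|\nabla u|=1+v$, and $H_\partial$ for the mean curvature. For every function $\varphi$,
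\begin{equation}\label{GREEN}
\int_{\partial\Omega}w\varphi=\int_\Omega\Big(\frac n\lambda\varphi-\langle\nabla u,\nabla\varphi\rangle\Big).
\end{equation}
With $G=Ric-\frac12Rg$, the quantities to be estimated are
\begin{gather*}
L=1+\sup|\nabla u|,\qquad\cD=\int_\Omega|S|^2+H\int_N\zeta v^2,\\
\cV=\cD+\int_\Omega\Big(\frac R2|\nabla u|^2-u\langle G,S\rangle\Big)+\int_{\partial\Omega}(1-\zeta)H_\partial w^2 .
\end{gather*}

In case (C), a \emph{modification} of $\Omega$ is a smooth domain contained in $\Omega$ which agrees with $\Omega$ outside $B_t$ and has $H_\partial\ge0$. Lemmas \ref{BASIC}--\ref{VIRIAL} and their proofs apply to modifications as well, with constants independent of $t$.

\subsection{The Integral Estimate}

\begin{lemma}\label{BASIC}
The following estimates hold:
\begin{enumerate}
\item $d\le Cs$, and hence $u\le CLs$ and $|uG|\le CLr^{-1-q}$;
\item $L\le C(1+\sup u/s)$;
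\item $\lambda^{-2}\int_\Omega v^2\le C(\cD+L^2)$;
\item $|S|\le C(\cD^{1/2}+L)\,d^{-n/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Clearly $d\le Cr$. Suppose that $\Omega$ contains a coordinate ball of radius $2\lambda$ centered outside $B_{3\lambda}$. Move it radially outward until it touches $N$. At the contact point $H\le(n-1+o(1))/2\lambda$, which is false. So $d\le3\lambda$ outside $B_{3\lambda}$.

(2) Let $z$ be a point of $\partial\Omega$ nearest to $x$. By the Riccati equation,
\begin{equation}\label{LAPD}
\Delta d(x)\le-H_\partial(z)+\int_{[z,x]}|Ric|
\end{equation}
in the barrier sense, and the resulting bounds hold for distributions. Fix $x$, let $a=c\,s(x)$ with $c$ small, and let $b=a+\sup_{B(x,a)}u$. On $B(x,a)\cap\{0<d<a/2\}$ we have $\Delta d\le1/a$. For $C$ large, the function
\[
b\Big[C\Big(\frac da-\frac{d^2}{a^2}\Big)+\frac{\dist(\cdot,x)^2}{a^2}\Big]
\]
has Laplacian at most $-n/\lambda$ on this set, and it dominates $u$ on the boundary. Therefore
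\begin{equation}\label{BARRIER}
u(x)\le Cb\,d(x)/a ,
\end{equation}
which is trivial when $d(x)\ge a/2$. The interior gradient estimate on $B(x,cd(x))$ now gives (2).

(3) Let $f\ge0$ be Lipschitz on $\Omega$ and supported in $\spt\zeta$. We claim that
\[
\int_\Omega f\le C\lambda\Big(\int_Nf+\int_\Omega|\nabla f|\Big).
\]
Integration along coordinate lines gives this bound for $\int_{\Omega\cap B_{10\lambda}}f$. Outside $B_{5\lambda}$, \eqref{LAPD} gives $\Delta d\le-1/\lambda$. Testing this with $\zeta_0(|x|/5\lambda)f$ bounds the rest. Now take $f=\zeta v^2$, and use $|\nabla v|\le|S|$, $|v|\le CL$ and, in case (C), $t^n=o(\lambda)$.

(4) Commuting derivatives gives $|\Delta S|\le Cr^{-2-q}(|S|+1/\lambda+L/r)$. The mean value inequality on $B(x,cd(x))$ and (1) yield $|S|\le C\cD^{1/2}d^{-n/2}+CLr^{-1-q}$. Finally, $1+q>n/2$.
\end{proof}

The next identity is where constant mean curvature enters. By the Ricci and Bianchi identities,
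\begin{equation}\label{DIV}
\dv(S-uG)=\tfrac12R\nabla u .
\end{equation}
On $\partial\Omega$ we have $\nabla u=-w\nu$, and hence
\begin{equation}\label{SNU}
S\nu=(H_\partial w-H)\nu-\nabla^{\partial\Omega}w .
\end{equation}
Where $H_\partial=H$, this is $Hv\nu-\nabla^Nv$. So $\int_N\langle S\nu,Z\rangle=\int_Nv\dv_NZ$ for every vector field $Z$ supported in $\spt\zeta$. For a field of endomorphisms $B$, put
\[
\cT(B)=\int_\Omega\langle S-uG,B\rangle-\int_Nv\tr_NB .
\]
The divergence theorem gives
\begin{equation}\label{POHO}
\cT(\nabla Z)=-\frac12\int_\Omega R\,\langle Z,\nabla u\rangle .
\end{equation}
We have no area bound with which to estimate the boundary term of $\cT$. The next lemma does without one.

\begin{lemma}\label{STRESS}
If $|B|\le C\zeta\lambda^{-1}r^{-q}$ and $|\nabla B|\le C\lambda^{-1}r^{-1-q}$, then $|\cT(B)|\le Ct^{\gamma-q}(\cD+L^2)$.
\end{lemma}
\begin{proof}
Choose $\beta\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ near $0$. Set $W=\lambda\beta(v)B\nabla u$ and $E=B+\nabla W$. Where $|v|\le1$ we have $|\nabla u|\le2$, so $|W|\le Cr^{-q}$. Because $\nabla^2u=S-g/\lambda$, the tensor $\nabla W$ contains the term $-\beta B$, and
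\[
|E|\le Cr^{-q}\big(|S|+|v|/\lambda\big)+Cr^{-1-q}.
\]
By Lemma \ref{BASIC}(3), $\|E\|\le Ct^{\gamma-q}(\cD^{1/2}+L)$. By \eqref{POHO}, $|\cT(\nabla W)|\le Ct^{2\gamma-2q}$. It remains to bound $\int_Nv\tr_NE$.

Choose $f\in C_c^\infty(-1,1)$ with $f(v)=v/(1+v)$ for $|v|\le\frac12$, and set $U=f(v)\nabla u$. Then $|U|\le C\min\{|v|,1\}$ and $|\nabla U|\le C(|S|+|v|/\lambda)$. The normal component of $(\tr E)U-EU$ along $N$ is $-(1+v)f(v)\tr_NE$. This equals $-v\tr_NE$ where $|v|\le\frac12$. Elsewhere $E=B$, and the difference is at most $Cv^2|B|$, whose integral is at most $Ct^{-q}\cD$. In $\Omega$,
\[
\dv\big((\tr E)U-EU\big)=(\nabla_jE^i_i-\nabla_iE^i_j)U^j+E^i_i\nabla_jU^j-E^i_j\nabla_iU^j .
\]
In the first term, the second derivatives of $W$ cancel by the Ricci identity. So the right side is bounded by
\[
C\big(r^{-1-q}|v|/\lambda+r^{-2-2q}+|E||S|+|E||v|/\lambda\big).
\]
We integrate over $\Omega\cap\spt\zeta$ and use Lemma \ref{BASIC}(3) again.
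\end{proof}

\begin{lemma}\label{VIRIAL}
We have $\cD\le CL^2$. Moreover,
\begin{align}
\cV&\le\big(Ct^{\gamma-q}+o(1)\big)L^2&&\text{in case (C)},\label{VC}\\
\cD+\tfrac12\mm|\nabla u(0)|^2&=o(L^2)&&\text{in case (E)}.\label{VE}
\end{align}
\end{lemma}
\begin{proof}
Integrate the divergence of $(S-uG)\nabla u$, using \eqref{DIV}, \eqref{SNU} and $\tr G=-\gamma R$:
\[
\int_\Omega\Big(|S|^2-u\langle G,S\rangle+\frac R2|\nabla u|^2\Big)+\int_{\partial\Omega}w(H_\partial w-H)=\frac\gamma\lambda\int_\Omega uR .
\]
Add \eqref{POHO} with $Z=\zeta X/\lambda$. Since $\cT(\zeta I)=\gamma\int_\Omega\zeta uR-(n-1)\int_N\zeta v$, we obtain
\begin{align}\label{MAIN}
\cV={}&H\int_{\partial\Omega}(1-\zeta)w+\frac\gamma\lambda\int_\Omega(1-\zeta)uR-\frac1\lambda\cT(X\otimes d\zeta)\notag\\
&-\frac1\lambda\cT\big(\zeta(\nabla X-I)\big)-\frac1{2\lambda}\int_\Omega\zeta R\,\langle X,\nabla u\rangle .
\end{align}
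Write $\Lambda=\cD^{1/2}+L$. The first line on the right vanishes in case (E). In case (C) it is at most $Ct^n\Lambda/\lambda=o(\Lambda)$, by \eqref{SIGN}, $v\le w$ and \eqref{GREEN}. The next term is controlled by Lemma \ref{STRESS}.

We split the last term with $\eta$ and $1-\eta$. The outer part is $o(L)$. This is clear if $\overline r\le C\lambda$. Otherwise we integrate by parts and use $u\le CL\lambda$, which gives the bound $CL\int_{|x|\ge\lambda}(|R|+|x||\nabla R|)$. The inner part is $o(L)$ by the integrability of $R_g$, except for the contribution of $B_{\rho/2}$ in case (E).

In case (C), it follows that $\cV\le(Ct^{\gamma-q}+o(1))\Lambda^2$. Also $\cV\ge\cD-CL\cD^{1/2}$. For $t_0$ large, this gives $\cD\le CL^2$ and \eqref{VC}.

In case (E), $\|uG\|=o(L)$, so
\[
\cD=-\frac12\int_{B_{\rho/2}}R\,\langle\nabla u+X/\lambda,\nabla u\rangle+o(\Lambda^2).
\]
Let $a=\nabla u(0)$. By Lemma \ref{BASIC}(4), $\nabla u=a-x/\lambda+O(\Lambda\rho^{-\gamma})$ on $B_{\rho/2}$. The inner product is therefore $|a|^2-a\cdot x/\lambda+O(\Lambda^2\rho^{-\gamma})$. By \eqref{MOMENTS} and $q>\gamma$, we get $\cD+\frac12\mm|a|^2=o(\Lambda^2)$. This gives $\cD\le CL^2$ and \eqref{VE}.
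\end{proof}

\subsection{The Gradient Estimate}

In case (C), let $d_\infty$ be the locally uniform limit of $d$. The next lemma uses that $N$ is connected, so that it passes through all scales between $\rho$ and $\lambda/2$.

\begin{lemma}\label{LIOU}
In case (C), let $f\ge0$ be continuous on $M$, zero on $\{d_\infty=0\}$ and harmonic elsewhere. If $f=O(r^{4/5})$, then $f\equiv0$.
\end{lemma}
\begin{proof}
Suppose that $f\not\equiv0$. Let $b(\tau)$ be the maximum of $f$ on $\overline B_\tau$, which is attained on $|x|=\tau$. Choose $\tau_j\ge j$ maximizing $b(\tau)\tau^{-9/10}$ on $[j,\infty)$. The barrier used for \eqref{BARRIER} gives $f(x)\le Cd_\infty(x)b(2|x|)/|x|$ for large $|x|$, and hence a gradient bound. So $f(\tau_jy)/b(\tau_j)$ and $d_\infty(\tau_jy)/\tau_j$ converge on $\R^n\setminus\{0\}$ to functions $\hat f$ and $\hat d$. Here $\hat d$ is the distance to a closed set $F\ni0$. The function $\hat f$ is harmonic off $F$ and vanishes on $F\setminus\{0\}$. It satisfies
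\[
\max_{|y|=1}\hat f=1,\qquad\hat f\le1\ \text{ for }|y|\le1,\qquad\hat f\le C|y|^{-1/10}\hat d\ \text{ for }|y|\ge1 .
\]

\noindent\textbf{Claim}: $\hat d$ is superharmonic off $F$.

Given the claim, the maximum principle yields $\hat f\le\epsilon(\hat d+|y|^{2-n})$ for every $\epsilon>0$, a contradiction.

On $\{0<\hat d<|y|\}$, the shortest segments to $F$ avoid the origin, and the claim follows from \eqref{LAPD}. Since $\hat d$ is locally semiconcave off $F$, it suffices to show that the convex set $\{\hat d=|y|\}$ has no interior. Suppose that it contains the ball of radius $\delta$ about $e$. Then $2z\cdot e+2\delta|z|\le|z|^2$ for $z\in F$. Hence
\[
z\cdot e+|z|^2\le-\delta|z|/2\qquad\text{for }z\in F,\ |z|\le\delta/3 .
\]
For $k_j\to\infty$ fast enough, the hypersurfaces $N_{k_j}/\tau_j$ have mean curvature tending to zero. They converge to a closed subset of $F$ which meets every sphere about the origin. For small $\epsilon>0$, the function $\varphi=z\cdot e+|z|^2+\epsilon\log|z|$ attains its maximum over the part of this subset in $|z|\le\delta/3$ only at points with $0<|z|<\delta/3$. So $\varphi$ has local maxima on $N_{k_j}/\tau_j$ converging to such a point. But the trace of its Euclidean Hessian on every hyperplane is at least $2(n-1)$, because $n\ge3$. The tangential Laplacian of $\varphi$ at these maxima is then positive, which is impossible.
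\end{proof}

\begin{prop}\label{LIP}
In both cases, $L\le C$ and $\cD\le C$.
\end{prop}
\begin{proof}
By Lemmas \ref{BASIC}(4) and \ref{VIRIAL}, and because $d\ge u/L$,
\begin{equation}\label{FLOW}
|\nabla P|\le C_1L^{2+\gamma}u^{-1-\gamma}|\nabla u| .
\end{equation}
So $\nabla u=0$ at a maximum point of $P-2C_1\gamma^{-1}L^{2+\gamma}u^{-\gamma}$. At such a point, $P=2u/\lambda\le CL$. Therefore $f=u/L$ satisfies $|\nabla f|^2\le C/L+Cf^{-\gamma}$. Where $f\ge d^{4/5}\ge1$, this gives $|\nabla f|\le CL^{-1/2}+Cd^{-1/5}$, because $\gamma\ge\frac12$. Integrating along a shortest geodesic from $\partial\Omega$, we find
\begin{equation}\label{SUBLIN}
f\le CL^{-1/2}d+C(1+d^{4/5}).
\end{equation}
Suppose that $L\to\infty$. By Lemma \ref{BASIC}(2), $f\ge cs$ at some point. By \eqref{SUBLIN}, $s$ stays bounded there. This is impossible in case (E). In case (C), $f$ converges to a non-zero function which contradicts Lemma \ref{LIOU}.
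\end{proof}

\subsection{The Blow-down}

\begin{lemma}\label{WEIGHT}
We have
\[
\int_N\eta\zeta|v|r^{-1-q}+\int_\Omega\eta|v|r^{-2-q}\le C .
\]
\end{lemma}
\begin{proof}
We first prove the one-sided bound
\begin{equation}\label{ONESIDE}
P\le1+Cs^{-\gamma}.
\end{equation}
Around a point with $u\ge\lambda/2$ there is a ball of radius $c\lambda$ on which $|\nabla v|\le C\lambda^{-n/2}$. By Lemma \ref{BASIC}(3), $|v|\le C\lambda^{-\gamma}$ at that point. Hence $P\le1+C\lambda^{-\gamma}$ at all critical points of $u$. The argument after \eqref{FLOW} then gives $P\le1+Cu^{-\gamma}$. This proves \eqref{ONESIDE} on $\{u\ge\kappa s\}$, for any fixed $\kappa>0$.

On $\{u\le\kappa s\}$, consider
\[
\Psi=s^{-\gamma}\Big(3-\frac u{\kappa s}-\frac{u^2}{\kappa^2s^2}\Big),\qquad s^{-\gamma}\le\Psi\le3s^{-\gamma}.
\]
At points of this set with $P>1$, we have $|\nabla u|^2\ge1-2\kappa\ge\frac12$. Since $|\nabla s|+s|\nabla^2s|\le C$, at these points
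\[
\Delta\Psi\le(-\kappa^{-2}+C\kappa^{-1})s^{-2-\gamma},\qquad\partial_\nu\Psi\ge(\kappa^{-1}-C)s^{-1-\gamma}\ \text{ on }N .
\]
There we also have $\Delta P\ge-Cs^{-2-\gamma}$ by \eqref{P}, and $\partial_\nu P=-2Hwv<0$ on $N$ by \eqref{SNU}. Fix $\kappa$ small. For $C_2$ large, $P-1-C_2\Psi$ is negative on $\{u=\kappa s\}$ and on $\partial M$, and it has no positive maximum elsewhere. This proves \eqref{ONESIDE}.

Where $v>0$ on $N$, we have $w>1$. So \eqref{ONESIDE}, \eqref{GREEN} and $2+q+\gamma>n$ give
\begin{equation}\label{VPLUS}
\int_N\eta\,v_+r^{-1-q}\le C\int_Nw\,\eta\,r^{-1-q-\gamma}\le C\int_\Omega r^{-2-q-\gamma}\le C .
\end{equation}
Let $Z=\zeta r^{-1-q}X$. By \eqref{SIGN} and $q<n-2$, we have $c\,\zeta r^{-1-q}\le\dv_NZ\le Cr^{-1-q}$. Lemma \ref{STRESS} applies to $(1-\eta)\nabla Z$, so \eqref{POHO} gives $\cT(\eta\nabla Z)=O(1)$. Its volume term is bounded, and hence so is $\int_N\eta\,v\dv_NZ$. Together with \eqref{VPLUS}, this bounds the first integral.

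For the second, apply the divergence theorem to $\eta\zeta|v|r^{-2-q}X$. Since $\dv(\zeta r^{-2-q}X)\ge c\,\zeta r^{-2-q}$,
\[
c\int_\Omega\eta\zeta|v|r^{-2-q}\le\int_N\eta\zeta|v|r^{-1-q}+\int_\Omega\big(|S|+|v|/\lambda\big)r^{-1-q}\le C .
\]
The region where $\zeta\neq1$ is bounded.
\end{proof}

\begin{lemma}\label{BLOW}
In case (C), let $T\to\infty$ with $T=o(\lambda)$. In case (E), let $T=\lambda$. Let $\hat u$ be a limit of $u(Ty)/T$, and let $D_i$ be the components of $\{\hat u>0\}$.
\begin{enumerate}
\item In case (C), there are one or two $D_i$. Each is a half-space on which $\hat u=\dist(\cdot,\partial D_i)$, and at least one has the origin on its boundary.
\item In case (E), each $D_i$ is a unit ball with some center $p_i$, on which $\hat u=(1-|y-p_i|^2)/2$.
\end{enumerate}
On $\R^n\setminus\{0\}$, the area measure of $N/T$ converges to the sum of the area measures of the $\partial D_i$, and $N/T\to\bigcup\partial D_i$ locally in the Hausdorff distance.
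\end{lemma}
\begin{proof}
Let $\kappa=\lim T/\lambda\in\{0,1\}$. After rescaling, $v\to0$ in $L^1$ on $\Omega$ and on $N$, locally away from the origin. In case (C) this follows from Lemma \ref{WEIGHT} and $q<n-2$. In case (E) the rescaled integrals of $v^2$ are $O(\lambda^{2-n})$, and the areas are locally bounded by \eqref{GREEN} and $1\le2w+4v^2$.

With Lemma \ref{BASIC}(4), we get $\partial^2\hat u=-\kappa I$ and $|\partial\hat u|^2+2\kappa\hat u=1$ on each $D_i$. So $\hat u$ agrees there with a polynomial of the stated form. By continuity, $D_i$ is the whole set where that polynomial is positive.

For test functions $\varphi$,
\[
\int_\Omega P\varphi=\int_\Omega\Big(\frac{n+2}\lambda u\varphi+\frac{u^2}2\Delta\varphi\Big),\qquad
\int_{\partial\Omega}w\varphi=\int_\Omega\Big(\frac n\lambda\varphi+u\Delta\varphi\Big).
\]
The same identities hold for $\hat u$ on each $D_i$, with $P=w=1$ and $\kappa$ in place of $1/\lambda$. The first shows that the volume measure of $\Omega/T$ converges to that of $\bigcup D_i$. The second then gives the convergence of the area measures. Hausdorff convergence follows from the monotonicity formula. In case (C), the limit meets every sphere about the origin, and $\R^n$ contains at most two disjoint half-spaces.
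\end{proof}

\section{Hypersurfaces which Meet a Fixed Compact Set}

In this section we are in case (C). By Proposition \ref{LIP}, $u$ converges locally uniformly to a function $u_\infty$ which is harmonic on $\{d_\infty>0\}$. It is not identically zero, by Lemma \ref{BLOW} with $T\to\infty$ slowly. Each component of $\Omega_\infty:=\{u_\infty>0\}$ is a component of $\{d_\infty>0\}$. Our aim is to show that these components are flat.

\begin{lemma}\label{RAY}
Every point of $\Omega_\infty$ is the starting point of a unit speed curve $\alpha:[0,\infty)\to\Omega_\infty$ with $d_\infty(\alpha(\tau))\ge c(1+\tau)$.
\end{lemma}
\begin{proof}
Let $W$ be the component containing the point. By \eqref{FLOW}, $|\nabla u_\infty|^2-Cu_\infty^{-\gamma}$ is non-decreasing along the gradient lines in $W$. If it is nowhere positive, then $u_\infty=O(r^{4/5})$ on $W$, as in \eqref{SUBLIN}. This contradicts Lemma \ref{LIOU} for $f=u_\infty1_W$. So there is a gradient line on which $|\nabla u_\infty|\ge c$. Along it, $u_\infty$ grows linearly, and so does $d_\infty\ge cu_\infty$. We join the given point to this line inside $W$.
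\end{proof}

\subsection{Removing the Necks}

To apply the positive mass theorem, we need the boundary to be graphical in some large annulus. This may fail for $N$, whose sheets can be joined by many small necks. We remove the necks by solving a Plateau problem inside $\Omega$. No comparison of masses before and after this operation will be needed, because \eqref{VC} holds for every modification.

Let $T\to\infty$ with $T^n=o(\lambda)$. If one of the planes in Lemma \ref{BLOW} misses the origin, we pass to a smaller sequence $T\to\infty$ for which it disappears. After a rotation,
\[
\hat u=\max\{y^n,0\}\qquad\text{or}\qquad\hat u=|y^n| .
\]

\begin{lemma}\label{NECK}
Fix an integer $J\geq1$, and let $t=8^{J+4}T$. For large $k$, there is a modification $\widetilde\Omega$ of $\Omega$ with the following properties:
\begin{enumerate}
\item $\Omega\setminus\widetilde\Omega\subset\{T/4\le|x|\le t,\ |x^n|\le o(T)\}$;
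\item in $\{4T\le|x|\le8^{J+2}T\}$, $\widetilde\Omega$ consists of a piece $D_+=\{x^n\ge f_+\}$ and, if $\hat u=|y^n|$, of a disjoint piece $D_-=\{x^n\le f_-\}$. Here $f_\pm$ are functions of $x^1,\dots,x^{n-1}$, and $f_\pm(T\,\cdot)/T\to0$ in $C^{2,1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal A=\{T<|x|<8^{J+3}T\}$. For $0<\epsilon<H$, let $E_\epsilon$ minimize $\mathrm{Per}(E)-\epsilon|E|$ among sets $E\subset\Omega$ which agree with $\Omega$ outside $\mathcal A$. For fixed $k$, a subsequence converges as $\epsilon\to0$ to a minimizer $E_0$ of the perimeter. We represent each of these sets by its measure-theoretic interior.

\emph{Step 1: mean convexity.} For $0\le\epsilon<H$,
\begin{equation}\label{VISC}
\begin{gathered}
\text{a smooth domain which locally lies in $E_\epsilon$ and touches $\partial E_\epsilon\setminus\partial M$}\\
\text{has mean curvature at least $\epsilon$ at the contact point.}
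\end{gathered}
\end{equation}
This is clear if the contact point lies on $N$. Otherwise, suppose that the mean curvature is less than $\epsilon$. We may assume that the contact is strict. Then we can add to $E_\epsilon$ a small cap bounded by a parallel hypersurface. The divergence theorem for the unit normal of the parallel hypersurfaces shows that the functional decreases, a contradiction.

For small fixed $\theta>0$, the functions $\pm x^n+\theta|x|^2/T$ are strictly convex near $\overline{\mathcal A}$ and have no critical points there. By \eqref{VISC}, their maxima on the support of $\Omega\setminus E_\epsilon$ lie on $N$. By Lemma \ref{BLOW}, $|x^n|=o(T)$ on this support.

\emph{Step 2: regularity in the middle of $\mathcal A$.} Since $N$ is strictly mean convex, the closure of $E_0$ does not meet $N\cap\mathcal A$, for otherwise we could cut off a cap in the same way. So $E_0$ locally minimizes perimeter in $\mathcal A$. Its boundary there is a stable minimal hypersurface whose singular set has codimension at least seven. After rescaling by $T$, it has bounded area and lies in a slab of width $o(1)$, and the metric converges to the Euclidean one in $C^3$. By the sheeting theorem of Schoen and Simon \cite[Theorem 1]{SS}, such a hypersurface is, on compact subsets, a disjoint union of graphs tending to zero. By elliptic estimates, they do so in $C^{2,1/2}$.

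The region between two consecutive graphs does not belong to $E_0$. Indeed, removing its part over a disk of radius $T$ would reduce the perimeter. There is at least one graph, because $E_0\subset\Omega$ and $N/T$ converges to the plane. With Step 1, this shows that $E_0$ has the form (2) on a slightly larger annulus. For fixed $k$, the sets $E_\epsilon$ are uniformly almost minimizing in $\mathcal A$, because the obstacle is smooth. So their boundaries converge to $\partial E_0$, smoothly near its regular points \cite{Mag}. We fix $\epsilon>0$ so small that $E=E_\epsilon$ has the form (2) as well.

\emph{Step 3: smoothing} (compare \cite{Gr}). The distance $d_E$ to the complement of $E$ is locally semiconcave in $E$. Consider a point $x$ in the end where it has a second order expansion and $\delta=d_E(x)$ is small. Let $z$ be the nearest boundary point, and let $\kappa$ be the restriction of $-\nabla^2d_E$ to $(\nabla d_E)^\perp$. Then $\kappa\ge-\nabla^2\dist(\cdot,z)\ge-2/\delta$.

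Take a hypersurface through $x$ with outward normal $-\nabla d_E$ and second fundamental form slightly larger than $\kappa$. It locally bounds a region on which $d_E\ge\delta$, and it has no focal point up to $z$. So its parallel hypersurface at distance $\delta$ touches $\partial E$ from inside at $z$. By \eqref{VISC} and the Riccati equation, $\tr\kappa\ge\epsilon-C\delta\ge\epsilon/2$.

It follows that, almost everywhere near $\partial E$, the Hessian of $d_E^{-2n}$ has trace at least $1$ on every hyperplane. As a distribution, this Hessian is locally the sum of a non-negative measure and a bounded term. Hence a mollification of $d_E^{-2n}$ at a small enough scale still has positive trace on every hyperplane near $\{d_E=\delta\}$. Its regular level sets there are strictly mean convex. They converge smoothly to $\partial E$ over compact parts of the smooth portion of $\partial E$, when first the mollification scale and then $\delta$ tend to zero. So one of them can be joined to $N$ by a cut-off function just outside $\overline{\mathcal A}$, keeping the mean curvature positive. This defines $\widetilde\Omega\subset E$.
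\end{proof}

\subsection{Flatness of the Limit}

Let $c_n=4(n-1)/(n-2)$. We use the following consequence of the positive mass theorem.

\begin{lemma}\label{PMT}
Let $Y$ be a non-compact Riemannian manifold with boundary which, outside a compact set, is isometric to finitely many exteriors of half-balls in a Euclidean half-space. Assign a positive constant to each end. Then there is no $c>0$ such that
\[
\cQ(\phi):=\int_Y\big(c_n|\nabla\phi|^2+R\phi^2\big)+2\int_{\partial Y}H_\partial\phi^2\ \ge\ c\,\big(1+\|\nabla\phi\|^2\big)
\]
for all smooth $\phi$ which equal these constants near infinity.
\end{lemma}
\begin{proof}
Suppose that the inequality holds. We discard the compact components. Write the metric near $\partial Y$ as $d\tau^2+g_\tau$. On the double of $Y$, use $d\tau^2+g_{\omega(\tau)}$, where $\omega$ is smooth, even, convex, and equal to $|\tau|$ for $|\tau|\ge\delta$. This metric is smooth and has Euclidean ends. In the collar, its scalar curvature is $2(H_\partial+O(\delta))\omega''+O(1)$. So the integral of $c_n|\nabla\phi|^2+R\phi^2$ over the double differs from the sum of $\cQ$ over the two halves by $o(1)(1+\|\nabla\phi\|^2)$ as $\delta\to0$.

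For small $\delta$, this integral is therefore coercive and has a positive infimum. A minimizer $\phi$ can be taken positive, and it solves $c_n\Delta\phi=R\phi$. In the $i$-th end, $\phi=a_i+b_i|y|^{2-n}+O_1(|y|^{1-n})$ with $a_i>0$. Integration by parts shows that the infimum is a positive multiple of $-\sum a_ib_i$, so some $b_i$ is negative. Multiplying the metric by $\phi^{4/(n-2)}$ gives a complete scalar-flat metric with an end of negative mass, which is impossible.
\end{proof}

\begin{prop}\label{RICCI}
The Ricci curvature vanishes on $\Omega_\infty$.
\end{prop}
\begin{proof}
Suppose that $Ric\not\equiv0$ on a small ball $U$ whose closure lies in $\Omega_\infty$.

\emph{Step 1: a gain in $U$.} There are $\mu>0$ and a metric $g'$, equal to $g$ outside a compact subset of $U$, for which
\begin{equation}\label{GAIN}
\int_U\Big(\frac{c_n}2|\nabla\phi|^2+R_{g'}\phi^2\Big)\ge\mu\int_U\phi^2\qquad\text{for all }\phi .
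\end{equation}
If $R_g\not\equiv0$ on $U$, take $g'=g$. Otherwise take $g'=g-\tau\varphi Ric$, with a cut-off function $\varphi\ge0$ and small $\tau>0$. The lowest Neumann eigenvalue of the form in \eqref{GAIN} vanishes at $\tau=0$, and its derivative there is $|U|^{-1}\int\varphi|Ric|^2>0$.

Let $\alpha$ be the curve of Lemma \ref{RAY} starting at the center of $U$. Choose $T\to\infty$ so slowly that $d(\alpha(\tau))\ge c(1+\tau)$ for $\tau\le T^2$. Fix a large $J$, and let $\widetilde\Omega$ be as in Lemma \ref{NECK}. The constants below do not depend on $J$, once $k$ is large.

\emph{Step 2: the flux has a sign.} Let $\tilde u$ be the torsion function of $\widetilde\Omega$. By the maximum principle,
\[
0\le u-\tilde u\le\sup_{\Omega\setminus\widetilde\Omega}u=o(T).
\]
So Lemma \ref{BASIC}(2) gives $|\nabla\tilde u|\le C$. By Lemma \ref{VIRIAL}, the domain $\widetilde\Omega$ has $\cD\le C$ and $\cV\le o(1)$. Hence, for one of the radii $\sigma=8T,\dots,8^JT$,
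\begin{equation}\label{SMALL}
\int_{\widetilde\Omega\cap\{\sigma\le|x|\le8\sigma\}}|\nabla^2\tilde u|^2\le C/J .
\end{equation}
By the boundary Schauder estimates, $\tilde u(Ty)/T\mp y^n\to0$ in $C^2$ on the part of $D_\pm$ in this annulus.

For any metric and any function $\psi$ which vanishes on the boundary of a domain, put
\[
\cJ=(\nabla^2\psi-\Delta\psi\,g-\psi G)\nabla\psi,\qquad Q=|\nabla^2\psi|^2-(\Delta\psi)^2-\psi\langle G,\nabla^2\psi\rangle .
\]
Then $\dv\cJ=\frac12R|\nabla\psi|^2+Q$, and $\langle\cJ,\nu\rangle=-H_\partial|\nabla\psi|^2$ on the boundary. So
\begin{equation}\label{FLUX}
\int f\Big(\frac R2|\nabla\psi|^2+Q\Big)+\int_\partial fH_\partial|\nabla\psi|^2=-\int\langle\cJ,\nabla f\rangle .
\end{equation}
Let $\chi$ be a cut-off function equal to $1$ on $B_{3\sigma}$ and to $0$ outside $B_{4\sigma}$. Take $\psi=\tilde u$ and $f=\chi$ on $\widetilde\Omega$. Since $R\ge0$, $H_\partial\ge0$ and $t^n=o(\lambda)$, the left side is at most $\cV+\int(1-\chi)\tilde u|G||S|+o(1)$, where $\cV$ and $S$ refer to $\tilde u$. Therefore
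\begin{equation}\label{FLUXSIGN}
\int_{\widetilde\Omega}\langle\cJ,\nabla\chi\rangle\ge-o(1).
\end{equation}

\emph{Step 3: attaching flat ends.} We treat each piece $D=D_\pm\cap\{\sigma\le|x|\le8\sigma\}$ separately. Let $a\in\R^n$ be the mean value of $\partial\tilde u$ on $D$, so that $a\to\pm e_n$. Let $y^1,\dots,y^{n-1}$ be orthonormal linear coordinates on $a^\perp$, and set $y^n=\tilde u/|a|$. These are coordinates on a part of $D$ corresponding to $\{2\sigma\le|y|\le7\sigma,\ y^n\ge0\}$. Write $g=dy^2+\theta$ there, and set
\[
e=|\partial\theta|+|\theta|/\sigma+\sigma^{-1-q}.
\]
By the $C^2$ convergence, \eqref{SMALL}, and the Poincar\'e inequality for $\partial\tilde u-a$ on $D$,
\begin{equation}\label{E}
\sup e=o(1/\sigma),\qquad\int e^2\le C/J .
\end{equation}
Let $\xi$ be a cut-off function equal to $1$ for $|y|\le5\sigma$ and to $0$ for $|y|\ge6\sigma$. We cut $\widetilde\Omega$ along $|y|=7\sigma$ in each piece, keep the inner part, and attach $\{|y|\ge7\sigma,\ y^n\ge0\}$. Call the result $Y$. Give it the metric $g'$ in the inner region and $dy^2+\xi\theta$ in each end.

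The covariant curvature tensor is a constant coefficient linear expression in the second derivatives of the metric, plus terms quadratic in the first derivatives. So the curvature tensor of the new metric is $\xi Rm_g+O(e/\sigma)$. For $\psi=|a|y^n$ and the new metric, it follows that
\[
|\cJ|+|\nabla^2\psi|\le Ce,\qquad|Q|\le Ce^2,\qquad\big||\nabla\psi|^2-|a|^2\big|\le C\sigma e .
\]
All these quantities vanish for $|y|\ge6\sigma$.

\emph{Step 4: the contradiction.} Let $\phi$ be a function on $Y$ which is $|a|+\varphi$ in each end, with $\varphi=0$ near infinity. By the Hardy inequality along rays, $\int_{|y|\ge2\sigma}\varphi^2/|y|^2\le C\|\nabla\phi\|^2$. The function $f_0=\phi^2/|\nabla\psi|^2$ satisfies
\[
|f_0-1|\le C(\sigma e+|\varphi|+\varphi^2),\qquad|\nabla f_0|\le C(1+|\varphi|)|\nabla\varphi|+Ce(1+\varphi^2).
\]
Apply \eqref{FLUX} with $f=(1-\chi)f_0$ and sum over the ends. On the support of $\nabla\chi$, neither the metric nor $\psi$ has changed. By \eqref{E} and \eqref{FLUXSIGN},
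\begin{align*}
\frac12\int_Y(1-\chi)R\phi^2+\int_{\partial Y}(1-\chi)H_\partial\phi^2
&\ge\int\langle\cJ,\nabla\chi\rangle-CJ^{-1/2}\big(1+\|\nabla\phi\|^2\big)\\
&\ge-CJ^{-1/2}\big(1+\|\nabla\phi\|^2\big).
\end{align*}
On the support of $\chi$ we have $H_\partial\ge0$, and $R\ge0$ outside $U$. With \eqref{GAIN}, this gives
\begin{equation}\label{QLOW}
\cQ(\phi)\ge\frac{c_n}2\|\nabla\phi\|^2+\mu\int_U\phi^2-CJ^{-1/2}\big(1+\|\nabla\phi\|^2\big).
\end{equation}

Follow $\alpha$ until it reaches $|x|=3\sigma$. Cover this arc by a chain of overlapping balls with radii $c(1+\tau)$, so that the radii $\varrho_i$ grow geometrically. The balls lie in $Y$, because all points of $\Omega\setminus\widetilde\Omega$ have $|x|\ge T/4$ and $d=o(T)$. By the Poincar\'e inequality, the mean values of $\phi$ on consecutive balls differ by at most $C\varrho_i^{-\gamma}\|\nabla\phi\|$. On the last ball, the mean value differs from $|a|$ by at most $C\sigma^{-\gamma}\|\nabla\phi\|$. Summing the geometric series, we obtain
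\[
1\le C\Big(\int_U\phi^2+\|\nabla\phi\|^2\Big).
\]
For $J$ large, \eqref{QLOW} now contradicts Lemma \ref{PMT}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM3}]
We are in case (C). In the stable case, $\lambda\to\infty$ and \eqref{ALT} follow from Lemma \ref{STABLE}.

\emph{The components of $\Omega_\infty$.} By Proposition \ref{RICCI} and dominated convergence, $\|uG\|\to0$. Now \eqref{VC} with $t\to\infty$ gives $\|S\|\to0$. So $\nabla u_\infty$ is parallel on each component $W$ of $\Omega_\infty$. Its length is $1$ by Lemma \ref{WEIGHT}, since $\int_Wr^{-2-q}=\infty$ by Lemma \ref{RAY}.

Hence $W$ is the Riemannian product of $(0,\infty)$ and the complete manifold $W\cap\{u_\infty=1\}$. The gradient lines go to infinity, where the curvature of $M$ tends to zero and the injectivity radius tends to infinity. So the second factor is flat and has no geodesic loops. It is therefore $\R^{n-1}$. By volume growth, there are at most two components.

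The geodesic flow extends each of these isometries to a proper local isometry of the closed half-space. Its boundary is totally geodesic, and it avoids $\partial M$ by the maximum principle. Two boundary sheets through one point must be tangent, because the half-balls which they bound are disjoint. They then coincide entirely. For two sheets of the same half-space, this would give an isometric involution of $\R^{n-1}$ without fixed points, which does not exist. For two different half-spaces, their closures would cover $M$, and the theorem would follow. So we may assume that the closure of $\Omega_\infty$ consists of one or two disjoint flat half-spaces. Let $\Pi=\partial\Omega_\infty$.

\emph{The limit contains nothing else.} We use two results of White \cite{Wh}, in a slight extension of $M$ across its boundary. First, consider the set $Z$ of points near which the area of $N_k$ is unbounded. Since $H_k\to0$, it satisfies the same maximum principle as the support of a stationary varifold. Second, if a closed set with this property lies on one side of a connected minimal hypersurface and touches it, then it contains that hypersurface.

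By \eqref{GREEN}, Lemma \ref{WEIGHT} and $1=w-v$, the set $Z$ is compact. It avoids $\Omega_\infty$, so it also avoids $\Pi$. Off $Z$, the $N_k$ converge to a stationary integral varifold $\mathbf v$ \cite{All}. The measures $w\,d\sigma$ converge to $\Delta u_\infty$, which is the area measure of $\Pi$. Since $w\le C$, the support of $\mathbf v$ contains $\Pi$. So $\mathbf v'=\mathbf v-|\Pi|$ is again a stationary integral varifold. Outside $B_{2t_0}$, its weight is the limit of $-v\,d\sigma$. By Lemma \ref{WEIGHT}, its mass in $B_{2\tau}\setminus B_\tau$ is $O(\tau^{1+q})=o(\tau^{n-1})$. By the monotonicity formula, its support is bounded, and hence avoids $\Pi$.

The local Hausdorff limit of $N_k$ thus lies in the disjoint union of $\Pi$ and the compact set $Z\cup\spt\mathbf v'$. Because $N_k$ is connected and $\overline r\to\infty$, this limit is $\Pi$. The multiplicity is one, so $N_k$ converges as a single graph by Allard's theorem \cite{All}. The points just beyond $\Pi$ therefore lie outside $\Omega_k$ for large $k$. Every point off the closure of $\Omega_\infty$ can be joined to such a point by a path avoiding $\Pi$. Hence $\Omega_k$ converges to the closure of $\Omega_\infty$.
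\end{proof}

\section{Uniqueness of the Leaves}

In this section, $m>0$.

\subsection{Local Uniqueness}

The next lemma is a form of the reduction used in \cite{Ye,Huang,EK}. We include the proof because we need it in every dimension.\begin{lemma}\label{LU}
Let $N$ and $N'$ be two sequences of CMC hypersurfaces with the same mean curvature $(n-1)/\lambda\to0$. If $N/\lambda$ and $N'/\lambda$ converge to the centered unit sphere in $C^2$, then $N=N'$ for large $k$.
\end{lemma}
\begin{proof}
Let $h_\lambda=h(\lambda\,\cdot)$, with $h$ extended to $\R^n$. Its $C^3$ norm near the unit sphere is at most $\epsilon=C\lambda^{-q}$. Each rescaled hypersurface has the form $\{\xi+(1+f(y))y:|y|=1\}$, with $\xi\to0$ and $f\to0$ in $C^2$. By Brouwer's theorem, we can choose $\xi$ so that $f$ is orthogonal to the linear functions. These form the kernel of $L_0=-\Delta_{S^{n-1}}-(n-1)$.

Fix $p>n$, and let $|f|$ be the $W^{2,p}$ norm. The equation for the mean curvature reads
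\[
L_0f+\ell(\xi)+E(\xi,f)=0,
\]
where $\ell$ is linear in $h_\lambda$. In $L^p$, both $\ell$ and $D_\xi\ell$ are $O(\epsilon)$, both $E$ and $D_\xi E$ are $O((\epsilon+|f|)^2)$, and $D_fE$ is $O(\epsilon+|f|)$. Projecting off the kernel gives $|f|+|f'|\le C\epsilon$ and $|f-f'|\le C\epsilon|\xi-\xi'|$. Projecting onto the kernel then gives
\begin{equation}\label{DIFF}
|F(\xi)-F(\xi')|\le C\epsilon^2|\xi-\xi'|,\qquad\text{where }F(\xi)=\int_{S^{n-1}}y\,\ell(\xi).
\end{equation}
With $e=h_\lambda(\xi+\cdot)$, we have
\[
-2\ell=\sum_{i,j}(e_{ij,i}-e_{ii,j})y^j+\dv_{S^{n-1}}\big(e(y,\cdot)^\top\big)+\tr_{S^{n-1}}e .
\]
Integration by parts on the sphere, and then on the ball, gives the identity behind \cite[Lemma 2.1]{Huang}:
\[
F(\xi)=-\frac12\int_{|x-\xi|<1}(x-\xi)\,\mathcal Lh_\lambda\,dx .
\]
Since $\mathcal Lh=o(|x|^{-n})$ has integral $\mm$, we find $DF=\frac12\lambda^{2-n}(\mm I+o(1))$ for $|\xi|\le\frac12$. As $\epsilon^2=o(\lambda^{2-n})$, \eqref{DIFF} forces $\xi=\xi'$, and then $f=f'$.
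\end{proof}

\subsection{The Position Estimate}

\begin{prop}\label{POS}
In case (E), $\rho/\lambda\to1$. If each $N$ is stable or outward minimizing, then $N$ is a leaf for large $k$.
\end{prop}
\begin{proof}
By \eqref{VE} and Proposition \ref{LIP}, $\nabla u(0)\to0$. By Lemma \ref{WEIGHT}, the mean value of $|v|$ on $B_{\rho/2}$ is $O(\rho^{2+q-n})$. By Lemma \ref{BASIC}(4), its oscillation there is $O(\rho^{-\gamma})$. So $P(0)\to1$, and therefore $u(0)/\lambda\to\frac12$. Thus one of the balls in Lemma \ref{BLOW} is centered at the origin, and $\rho/\lambda\to1$. By Allard's theorem and elliptic estimates, $N/\lambda$ converges in $C^2$ with multiplicity one, except at points where two balls touch.

Suppose that a second ball touches the centered one. Points have zero capacity on a sphere of dimension $n-1\ge2$. So each of the two spheres carries a function which vanishes near the contact points and has negative second variation. For large $k$, we get two such functions on $N$ with disjoint supports. A linear combination with mean value zero shows that $N$ is not stable.

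Next, take a cylinder of small radius $\delta$ and height $2\delta^2$, centered at the contact point and with axis normal to the spheres. For large $k$, its top and bottom lie in $\Omega/\lambda$. Adding it to $\Omega/\lambda$ removes area at least $c\delta^{n-1}$ and adds at most $C\delta^n$. So $N$ is not outward minimizing.

Under either hypothesis, the centered ball is therefore isolated. Since $N$ is connected, $N/\lambda$ converges to the centered unit sphere in $C^2$. The same holds for the leaves $\Sigma_H$, which are stable. By Lemma \ref{LU}, $N=\Sigma_H$.
\end{proof}

\subsection{Global Uniqueness}

\begin{proof}[Proof of Theorems \ref{THM1} and \ref{THM2}]
Assume that $K$ meets no flat half-space, and take a sequence of counterexamples with $V\to\infty$. Then $\lambda\to\infty$ and \eqref{ALT} holds, by hypothesis or by Lemma \ref{STABLE}. In case (C), Theorem \ref{THM3} shows that a limit point of $\Omega_k\cap K$ lies in a flat half-space, which is excluded. So we are in case (E), and Proposition \ref{POS} gives a contradiction.

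Conversely, suppose that a point of $K$ lies in a flat half-space. It then lies in closed round balls of every radius inside that half-space. Their boundaries are stable CMC hypersurfaces. The large ones are not leaves, because the leaves exhaust $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{RT}]
We may assume $\frac12<q<1$. Suppose that $W$ is a flat half-space, with height function $\psi$. Since $\nabla^2\psi=0$, we have $\partial^2\psi=O(|x|^{-1-q})$ on $W$. Along a normal ray, $|x|$ is comparable to the arc length. Hence, for some unit vector $a$,
\[
\partial\psi=a+O(|x|^{-q}),\qquad\psi=a\cdot x+O(|x|^{1-q})
\]
on this ray. These expansions extend from the ray along arcs of great circles in the coordinate spheres, as long as $\psi$ stays positive. So, outside a compact set, $W$ contains $\{a\cdot x\ge C|x|^{1-q}\}$, and $G$ vanishes there.

By the Regge--Teitelboim condition, $G=O(|x|^{-3-q})$ on the antipodal region. The remaining band in $\{|x|=\tau\}$ has area $O(\tau^{2-q})$, and $G=O(\tau^{-2-q})$ on it. The curvature formula for the mass \cite[Section 1]{Huang} gives
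\[
m=-\frac1{8\pi}\lim_{\tau\to\infty}\int_{|x|=\tau}G_{ij}\,x^i\frac{x^j}{|x|}\,d\sigma_e .
\]
The integral is $O(\tau^{-q}+\tau^{1-2q})$. Hence $m=0$, a contradiction.
\end{proof}

\end{document}
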